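\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}
\usepackage[hcentering, vcentering, total={5.9in, 8.2in}]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\SFH}{\operatorname{SFH}}
\newcommand{\Hom}{\operatorname{Hom}}
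\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\CFr}{\operatorname{CFr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\OT}{\operatorname{OT}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title{Rigidity without Tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the contact structures on a closed oriented $3$-manifold never satisfy the $h$-principle in families. On a rational homology sphere this is so in each $\Spinc$ class: the class contains either a tight contact structure, or a sphere of overtwisted ones that is contractible through plane fields but not through contact structures. The obstruction is extracted from sutured Floer homology by means of a chain complex of tight balls. As an application, we obtain non-contractible families of bypasses and of overtwisted disks in manifolds that have no tight contact structure.
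\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Eliashberg's theorem \cite{ElOT} identifies overtwisted contact structures on a closed $3$-manifold, up to isotopy, with plane fields up to homotopy. It extends to families whose members share an overtwisted disk. The behavior of families without a common disk is a basic question that it leaves open. This is also a question about spaces of bypasses, where Farias and Fern\'andez \cite{FF} showed that only intersections can matter: a family of bypasses is contractible as soon as one bypass avoids all of its members away from the attaching arc.

Both rigidity and flexibility occur. Chekanov and Vogel \cite{Vogel} found a formally trivial but non-contractible loop of overtwisted contact structures on $\NS^3$, while Fern\'andez \cite{Fer} found a class of overtwisted structures for which no disk needs to be fixed. The example on $\NS^3$ is one half Lutz twist away from the tight structure, which suggests that the rigidity of overtwisted families is inherited from tight structures. Some closed manifolds have no tight contact structure at all \cite{EHnon,LS}, and on these one could hope for a complete $h$-principle.

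We prove that no closed $3$-manifold is flexible in this sense. Floer homology forces rigidity, and where there is no tight structure to carry it, it appears in a higher homotopy group.

\subsection{Main result}
Let $Y$ be a closed, connected, oriented $3$-manifold. We write $\CC(Y)$ for the space of all positive cooriented contact structures on $Y$, and $\PP(Y)$ for the space of cooriented plane fields. A plane field determines a $\Spinc$ structure. The unions of components that correspond to $\s\in\Spinc(Y)$ are denoted by $\CC(Y,\s)$ and $\PP(Y,\s)$.

\begin{theorem}[Rigidity without Tightness]\label{thm:main}
Let $Y$ be a closed, connected, oriented $3$-manifold.
\begin{enumerate}[label=(\roman*)]
\item The inclusion $\CC(Y)\hookrightarrow\PP(Y)$ is not a weak homotopy equivalence.
\item If $Y$ is a rational homology sphere, then for every $\s\in\Spinc(Y)$ the inclusion $\CC(Y,\s)\hookrightarrow\PP(Y,\s)$ is not a weak homotopy equivalence.
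\end{enumerate}
\end{theorem}

\begin{remark}
A tight contact structure already makes the inclusion non-injective on $\pi_0$. The content of the theorem therefore lies in the manifolds and $\Spinc$ classes that have none, and it applies without our having to know which these are. The proof is not constructive: it does not identify the component or the homotopy group in which the $h$-principle fails. Nor do we prove that some overtwisted component fails it when the class also contains a tight structure.
\end{remark}

The proof uses a chain complex attached to a handlebody cut along disks. Its generators are the ways of filling the pieces with tight balls. Its homology $T_*$ is the starting page of two different spectral sequences. One computes the failure of the $h$-principle on the handlebody, and the other computes sutured Floer homology. We reach closed manifolds by stabilizing the Legendrian spine of the complementary handlebody infinitely many times.

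In degree zero, $T_*$ is Honda's state traversal \cite{HondaGluing}. The relation between contact categories and Floer algebras is due to Zarev \cite{ZarevJoin}, Mathews \cite{Mathews} and Honda--Tian \cite{HT}. Limits of sutured Floer groups under stabilization appear in \cite{EVZ} for knots, and winding sutures along arcs appear in \cite{LiYe}. Families of convex surfaces were treated by soft methods in \cite{FMP}; here we use a resolution of Galatius and Randal-Williams \cite{GRW}. The closest earlier link between Floer homology and families of contact structures is the invariant of Mu\~noz-Ech\'aniz \cite{ME}, which assigns a monopole class to a given family. Our argument goes in the opposite direction, from a Floer class to the existence of a family.

\subsection{Applications to overtwisted contact $3$-manifolds}
The first consequence is the existence of exotic families of overtwisted structures with no tight structure behind them.

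\begin{corollary}\label{cor:spheres}
Assume that $Y$ has no tight contact structure. Then there are an overtwisted contact structure $\xi$ on $Y$ and an integer $k\geq1$ such that
$$\pi_k(\CC(Y),\xi)\rightarrow\pi_k(\PP(Y),\xi)$$
is not injective. On any rational homology sphere, such a $\xi$ exists in every $\Spinc$ class that contains no tight contact structure.
\end{corollary}

This applies to the Poincar\'e sphere with the orientation considered in \cite{EHnon}, to all the Seifert manifolds without tight structures found in \cite{LS}, and to their connected sums with arbitrary closed manifolds.

In the complement of a fixed overtwisted disk, spaces of bypasses are contractible and overtwisted disks satisfy the $h$-principle \cite{FF}. For the contact structures above, both statements fail once that disk is no longer removed. Let $\mathcal B_\gamma(\Sigma,(Y,\xi))$ be the space of bypass embeddings for a convex surface $\Sigma$ with a fixed germ along the attaching arc $\gamma$. Let $\Emb^{\OT}(\D^2,(Y,\xi))$ be the space of overtwisted disk embeddings, and $\CFr(Y,\xi)$ the bundle of contact frames.

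\begin{corollary}\label{cor:bypasses}
Let $\xi$ be as in Corollary \ref{cor:spheres}.
\begin{enumerate}[label=(\roman*)]
\item Let $B$ be a Darboux ball and let $\gamma\subseteq\partial B$ be an attaching arc along which an exterior bypass disconnects the dividing set. Then $\mathcal B_\gamma(\partial B,(Y,\xi))$ is non-empty and not weakly contractible. In particular, it contains a compact family with no bypass in the middle.
\item The $1$-jet evaluation map $\ev_0:\Emb^{\OT}(\D^2,(Y,\xi))\rightarrow\CFr(Y,\xi)$ is not a weak homotopy equivalence.
\end{enumerate}
\end{corollary}

\subsection{Outline}
Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:states} we define $T_*$ and compare it with spaces of contact structures and with Floer homology (Theorem \ref{thm:states}). Theorem \ref{thm:main} is proved in Section \ref{sec:closed}, and the corollaries in Section \ref{sec:applications}.

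\section{Preliminaries}\label{sec:prelim}

We recall convex surfaces in \ref{subsec:convex}, Eliashberg's theorem and its consequences for balls in \ref{subsec:balls}, stabilizations in \ref{subsec:FT}, and bordered sutured Floer homology in \ref{subsec:bordered}. Homology has coefficients in $\F=\Z/2$ unless we speak of $H_1$ of a $3$-manifold.

If $M$ is compact and a contact germ is fixed along $\partial M$, then $\CC(M)$ and $\PP(M)$ consist of the contact structures and plane fields that agree with the germ near $\partial M$. We allow Legendrian corners, where two convex faces meet. The ends of the two dividing sets alternate along a corner, and rounding it joins each end to its neighbor on a fixed side. The dividing set of $\partial M$ always means the rounded one.

\subsection{Convex surfaces and bypasses}\label{subsec:convex}
A bypass attachment changes a dividing set inside a disk that meets it in three parallel arcs, by rotating these arcs one sixth of a turn. The three dividing sets obtained by repeating this form a \emph{bypass triple}. We use the following facts \cite{ElTight,Giroux,GirouxBif,Honda,HondaGluing}.
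\begin{enumerate}[label=(C\arabic*)]
\item A convex sphere has a tight neighborhood if and only if its dividing set is connected. Any other convex surface has one if and only if its dividing set has no contractible closed component.
\item A ball with convex boundary and connected dividing set has exactly one tight contact structure up to isotopy.
\item A trivial bypass adds an invariant layer. On a sphere, a bypass between two connected dividing sets is trivial.
\item A tight contact structure on $\D^2\times[0,1]$, with convex top and bottom and vertically invariant near the side, is a finite union of bypass layers.
\end{enumerate}
Inspecting the five ways of joining six points outside a disk gives one more fact.
\begin{enumerate}[label=(C\arabic*),resume]
\item A bypass triple on a sphere has either zero or two connected members.
\end{enumerate}
By (C1) and (C3), attaching a sequence of bypasses to a tight ball gives a tight ball if and only if all the successive dividing sets are connected.

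Let $D\subseteq M$ be a properly embedded surface with Legendrian boundary and with a neighborhood $D\times(-\delta,\delta)$. Fix a contact form near $\partial M$ which is $\beta_\partial+u_\partial\,dt$ in this neighborhood, with $\beta_\partial$ and $u_\partial$ independent of $t$. A form $\beta+u\,dt$ that is independent of $t$ is contact when
\begin{equation}\label{eq:convex}
u\,d\beta+\beta\wedge du>0 .
\end{equation}
The dividing set of $D$ is then $u^{-1}(0)$.

\begin{lemma}[Giroux]\label{lem:giroux}
Fix a solution $(\beta_u,u)$ of \eqref{eq:convex} equal to $(\beta_\partial,u_\partial)$ near $\partial D$. Consider the contact forms on $M$ whose restriction $\beta$ to $D$ satisfies \eqref{eq:convex} with this $u$. The inclusion of those that equal $\beta_u+u\,dt$ near $D$ is a weak homotopy equivalence, and the required homotopies can be supported arbitrarily close to $D$.
\end{lemma}
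\begin{proof}
Let $\alpha$ vary in a compact family. The forms $\alpha$ and $\beta+u\,dt$ agree on $TD$, so the segment between them is contact near $D$. By Gray's theorem we may deform $\alpha$, keeping $\beta$, until it equals $\beta+u\,dt$ near $D$. Since \eqref{eq:convex} is convex in $\beta$, the segment from $\beta$ to $\beta_u$ gives a homotopy of invariant germs. It extends to a homotopy supported near $D$ by the realization theorem with parameters \cite{Giroux,GM}. Neither step moves the forms that already have the prescribed germ.
\end{proof}

\subsection{Contact structures on balls}\label{subsec:balls}

\begin{theorem}[Eliashberg \cite{ElOT}]\label{thm:OT}
Let $M$ be compact and connected. Fix contact germs along $\partial M$ and along an overtwisted disk in the interior. The contact structures with these germs form a space weakly equivalent to that of the plane fields with these germs.
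\end{theorem}

We need three standard consequences. Two overtwisted structures that are homotopic in $\PP(M)$ are homotopic in $\CC(M)$. The map $\CC(M)\to\PP(M)$ is a weak equivalence if every collar of $\partial M$ is overtwisted. Finally, this map is onto on $\pi_0$, and on all homotopy groups at overtwisted base points. For the last statement one creates a fixed disk in a collar. If $M$ is closed, one creates instead a rotationally symmetric disk centered at a fixed point and tangent there to the given plane.

Let $\D^3$ be the Darboux ball and put $R=H_*(\CC(\D^3))$. Suppose that $M$ and $\partial M$ are connected and non-empty. A compact family in $\CC(M)$ is constant on a collar of $\partial M$, so we can insert a second family into a Darboux ball of that collar. Any two Darboux balls of the collar are isotopic in it, and two disjoint ones can be exchanged. Hence $R$ is a commutative graded ring, whose unit is the tight class, and $H_*(\CC(M))$ is an $R$-module. When balls are glued along disks of their boundaries to form a larger ball, the gluing map is $R$-multilinear.

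Let $\eps\in R_0$ be the class of the overtwisted structure that is homotopic to the tight one as a plane field. Then $\eps^2=\eps$. Inserting it induces the identity on $H_*(\PP(M))$, and $\eps[\xi]=[\xi]$ for every overtwisted $\xi$. \emph{Thus the $h$-principle fails whenever $\eps$ is not the identity on $H_*(\CC(M))$.} Put
$$A=(1+\eps)R .$$
By (C2), $A_0=\F$. We will need nothing else about $A$.

\begin{lemma}\label{lem:ball}
Let $Q$ be a ball with convex boundary. If its dividing set is disconnected, then $(1+\eps)H_*(\CC(Q))=0$. If it is connected, then $(1+\eps)H_*(\CC(Q))$ is a free $A$-module generated by the image of the tight class.
\end{lemma}
\begin{proof}
In the first case $\CC(Q)\simeq\PP(Q)$, by (C1) and Theorem \ref{thm:OT}. In the second, the interior of the tight ball is exhausted by Darboux balls, by (C2) and Giroux realization. Every compact family in $\CC(Q)$ differs from the tight structure only inside one of them. The inclusion of one Darboux ball in another induces a weak equivalence, as one sees by conjugating with a contraction. So insertion gives $\CC(\D^3)\simeq\CC(Q)$.
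\end{proof}

\subsection{Stabilizations and Fuchs--Tabachnikov}\label{subsec:FT}
We use the Fuchs--Tabachnikov theorem \cite{FT} with parameters \cite{CdP,Murphy}, relative to the ends of the curves; see also \cite[Theorem 2.8]{dPN}.

\begin{theorem}\label{thm:FT}
Let $a_z$, $z\in\D^{k+1}$, be a family of formal Legendrian embeddings of a finite union of arcs into a contact $3$-manifold. Assume that it is constant and Legendrian near the endpoints, and Legendrian for $z\in\partial\D^{k+1}$. If sufficiently many positive and negative stabilizations are added to each arc, the family over $\partial\D^{k+1}$ extends to a family of Legendrian embeddings over $\D^{k+1}$, relative to the endpoints.
\end{theorem}

The boundary of a standard neighborhood of a Legendrian arc contains an annulus whose core is a meridian, and two dividing arcs span this annulus. Stabilizing the arc inside its neighborhood enlarges the complement by one bypass layer \cite{EHknots,EVZ}. The attaching arc goes once around the annulus, and the dividing set changes by a Dehn twist along the meridian. The third member of the triple consists, in the annulus, of a meridian and two boundary-parallel arcs. In particular, it is unchanged up to isotopy by that Dehn twist.

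\subsection{Bordered sutured Floer homology}\label{subsec:bordered}
We regard Floer complexes as ungraded complexes over $\F$. The sutured Floer homology $\SFH$ of a ball with one suture is $\F$. It vanishes for an irreducible manifold whose sutures are disconnected and have a contractible component \cite{Juhasz}. By convention it vanishes for unbalanced manifolds.

A \emph{marked surface} $F$ is a finite union of oriented disks $F_i$. Each has a positive even number of marked boundary points, and the arcs between them are signed alternately. The \emph{Euler vector} of a dividing set $\Gamma$ on $F$ is
$$e(\Gamma)=\big(\chi(R_+\cap F_i)-\chi(R_-\cap F_i)\big)_i .$$
A \emph{piece} from $F$ to $F'$ is a compact oriented $3$-manifold whose boundary contains disjoint copies of $F$ and $F'$, with sutures on the rest of the boundary that end at the marked points. The \emph{cap} of $\Gamma$ is the piece $F\times[0,1]$ from $\emptyset$ to $F$, with $\Gamma$ drawn on its top face.

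\begin{theorem}[Zarev \cite{Zarev,ZarevJoin}; Etnyre--Vela-Vick--Zarev \cite{EVZ}]\label{thm:bordered}
Let $\MM(F)$ be the dg category of perfect modules over the bordered algebra of $F$, so that $\MM(\emptyset)$ consists of complexes.
\begin{enumerate}[label=(Z\arabic*)]
\item A piece $Q$ from $F$ to $F'$ defines a dg functor $[Q]:\MM(F)\to\MM(F')$, which we regard as an object if $F=\emptyset$. Up to quasi-isomorphism, gluing corresponds to composition and a product piece to the identity. If $F=F'=\emptyset$, the homology of $[Q]$ is $\SFH(Q)$.
\item For pieces $Q,Q'$ from $\emptyset$ to $F$, the homology of $\Hom([Q],[Q'])$ is the sutured Floer homology of the mirror image of $Q$ glued to $Q'$, with the ends of the sutures shifted by one marked point.
\item The caps of dividing sets without closed components generate $\MM(F)$ under cones and summands. The category splits according to their Euler vectors. In a manifold glued along $F$, each relative $\Spinc$ summand of $\SFH$ has a single Euler vector. Two summands that differ by $h\in H_1$ have Euler vectors that differ by $2(h\cdot F_i)_i$, up to a universal sign.
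\item On the disk with six marked points, the caps of the three members of a bypass triple form an exact triangle.
\end{enumerate}
\end{theorem}

Statement (Z2) is also discussed in \cite{AL}. We will not need to identify any map with a contact gluing map.

\section{The complex of tight states}\label{sec:states}

In this section we define $T_*$ and prove Theorem \ref{thm:states}, which is the main ingredient of Theorem \ref{thm:main}.

\subsection{States and moves}
Let $H$ be a handlebody of positive genus, with a contact germ along its convex boundary whose dividing set $\Gamma_H$ has no contractible component. Let $D$ be a union of disjoint properly embedded oriented disks $D_i$, each with Legendrian boundary meeting $\Gamma_H$. We call $(H,D)$ a \emph{cut handlebody} if $D$ cuts $H$ into a union $B_-$ of \emph{lower} balls and a union $B_+$ of \emph{upper} balls, with $B_\pm$ on the $\pm$ side of every disk.

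A \emph{state} is an isotopy class of dividing sets on $D$ without closed components. Number the points of $\Gamma_H\cap\partial D_i$ by consecutive integers, and the ends of a state by half-integers. We do this so that rounding joins the end $k+\frac12$ to $k+1$ in the ball below the disk, and to $k$ in the ball above it.

The states are the objects of an $\F$-linear category $\TT$. Let $\TT(\Gamma,\Gamma')=\F$ if every ball of $D\times[0,1]$, with $\Gamma$ at the bottom and $\Gamma'$ at the top, has connected dividing set. Otherwise let $\TT(\Gamma,\Gamma')=0$. The generator stands for the tight structure. The composition of two generators is the generator if the union of the two tight structures is tight, and is zero otherwise. In the same way, $B_-$ and $B_+$ define a covariant module $N_-$ and a contravariant module $N_+$, with values $\F$ or $0$. Put
$$T_*(H,D)=\Tor_*^{\TT}(N_-,N_+).$$
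Concretely, $T_*$ is the homology of the bar complex. Its generators in degree $p$ are the sequences of states $(\Gamma_0,\dots,\Gamma_p)$ on parallel copies of $D$ for which all the complementary balls have connected dividing sets. The differential is the sum of those deletions of one state that leave all the balls tight.

The states of a generator have a common Euler vector $e$, so $T_*$ splits into summands $T_*(H,D;e)$. Likewise $\CC(H)$ is the disjoint union of spaces $\CC(H;e)$, according to the values of the relative Euler class on the disks.

A \emph{move} enlarges $H$ by a contact collar, and $D$ by convex annuli in the collar. We use two kinds.

\emph{Bypass move.} Attach a bypass along an arc in $\partial H\cap B_+$ that creates no contractible component, and extend $D$ vertically. The category $\TT$ and the module $N_-$ do not change. By (C3), the map $N_+(\Gamma)\to N_+'(\Gamma)$ given by gluing is non-zero whenever both sides are.

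\emph{Finger move.} Attach an invariant collar, and move $\partial D$ in it so that an arc of $\Gamma_H\cap B_-$ crosses $\partial D$ and forms a small bigon in $B_+$. Call the two new intersection points $p$ and $q=p+1$. The annuli can be taken vertical outside the sector between the two old intersection points adjacent to $p$ and $q$. In this sector the dividing set has one end on the inner side and three on the outer side. So it is a spanning arc together with a chord around $p$ or around $q$. A chord around $q$ would close the bigon into a contractible circle, contradicting the tightness of the collar. Hence each state acquires the chord around $p$.

After rounding, this chord joins $p$ to $q$ in the ball below, and $p-1$ to $p$ in the ball above. In both cases the dividing set of the ball changes by an isotopy within a disk. By (C2), each ball has only acquired an invariant layer. So a finger move sends the generators of $\TT$ and $N_\pm$ to generators.

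Thus each move induces a map on $T_*$, and shifts Euler vectors by a constant. Isotopies of $\partial D$ that keep it transverse to $\Gamma_H$ change nothing, and we make them without comment.

\begin{lemma}\label{lem:moves}
Consider a bypass layer on $\partial H$ that creates no contractible component. It is the union of the collars of a finite sequence of moves, in which every bypass except the last is trivial.
\end{lemma}
\begin{proof}
Push $\partial D$ off the attaching arc, over one of its ends. If the arc then lies in $B_-$, push a piece of $\partial D$ across it. This brings the arc into $B_+$ by steps that each create a bigon between $\partial D$ and $\Gamma_H$. A bigon in $B_+$ is a finger move. It remains to push an arc $s$ of $\Gamma_H\cap B_+$ across $\partial D$ at a point $y$, forming a bigon in $B_-$.

Let $k$ be one of the two points of $\Gamma_H\cap\partial D$ adjacent to $y$. Apply a finger move to the strand through $k$, on the side away from $y$. The strand now crosses $\partial D$ at three consecutive points $k,k',k''$, with $k,k'$ joined in $B_-$ and $k',k''$ joined in $B_+$. Take the attaching arc in $B_+$ that starts on $s$, passes near $y$, crosses the strand just above $k$, and ends on the arc from $k'$ to $k''$.

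One of the other two members of its triple has a circle through $k$ and $k'$. In the remaining member, the strand runs straight through $k''$ and $s$ makes a detour through $k$ and $k'$. This is the configuration we want. The two choices of $k$ give mirror-image pictures, so for one of them the bypass produces this member. That bypass changes $\Gamma_H$ by an isotopy within a disk, and is trivial.
\end{proof}

\begin{theorem}\label{thm:states}
Let $(H_0,D_0)\subseteq(H_1,D_1)\subseteq\cdots$ be a sequence of moves, and let $e_r$ be Euler vectors that correspond under them. Put $T_*=\colim_r T_*(H_r,D_r;e_r)$.
\begin{enumerate}[label=(\alph*)]
\item $T_*=0$ if and only if $\eps$ is the identity on $\colim_r H_*(\CC(H_r;e_r))$.
\item Assume that there is one lower and one upper ball. The moves induce maps of sutured Floer groups, with the same shifts of Euler vectors, such that
$$T_*=0\quad\Longrightarrow\quad\colim_r\SFH(H_r;e_r)=0 .$$
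A finger move induces an isomorphism. The map of a bypass move lies in an exact triangle, which splits by Euler vectors and whose third term is the group of the third member of the triple.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:states}(a)}
We deduce the statement from the following lemma, which is proved afterwards.

\begin{lemma}\label{lem:ss}
For a cut handlebody there is a first quadrant spectral sequence converging to $H_*(\CC(H;e))$. From $E^2$ on, it is natural with respect to moves and to $\eps$, and $\eps$ acts as an idempotent. Moreover,
$$(1+\eps)E^2_{p,q}\cong\bigoplus_{i+j=p}T_i(H,D;e)\otimes W_{j,q},$$
where $W_{0,0}=\F$ and $W_{j,0}=0$ for $j>0$. Moves act as the identity on $W$.
\end{lemma}

Pass to the colimit, and consider the direct summand $\bar E=(1+\eps)E$ of the spectral sequence. If $T_*=0$, then $\bar E^\infty=0$. So the idempotent $1+\eps$ is nilpotent in each degree of the abutment, and therefore zero.

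Otherwise let $p$ be minimal with $T_p\neq0$. All the columns of $\bar E^2$ to the left of the $p$-th vanish, and $\bar E^2_{p,0}=T_p$. No differential can enter or leave this position. Hence $\bar E^\infty_{p,0}\neq0$, and $\eps$ is not the identity on the abutment. \qed

\begin{proof}[Proof of Lemma \ref{lem:ss}]
\emph{The resolution.} We work with contact forms, in the setting of Lemma \ref{lem:giroux}. A \emph{marker} is a pair $m=(f,u)$ of functions on $D$ such that
\begin{itemize}
\item $f$ takes values in $(-\delta,\delta)$ and is locally constant near $\partial D$;
\item $u$ is part of a solution $(\beta_u,u)$ as in Lemma \ref{lem:giroux}.
\end{itemize}
We fix one $\beta_u$ for each $u$. Write $m<m'$ if $f<f'$ everywhere. Let $U_m$ be the open set of contact forms whose restriction to the graph of $f$ satisfies \eqref{eq:convex} with $u$.

Given a contact form and finitely many markers, the form lies in $U_m$ for some $m$ larger than all of them. Indeed, take a level above all their graphs and perturb it, away from the boundary, to a convex graph \cite{Giroux,Honda}. Its function $u$ can be made equal to $u_\partial$ near $\partial D$ by a logarithmic cut-off, since the characteristic foliation is tangent to $\partial D$.

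Consider the semi-simplicial space
$$X_p=\coprod_{m_0<\dots<m_p}U_{m_0}\cap\dots\cap U_{m_p}.$$
Over each contact form, the markers form a non-empty directed set, and each of them persists on a neighborhood of that form. By \cite[Theorem 6.2]{GRW}, the realization of $X_\bullet$ is weakly equivalent to $\CC(H)$. We take the spectral sequence of its skeletal filtration.

\emph{The second page.} By Lemma \ref{lem:giroux}, each intersection is weakly equivalent to a product
$$\CC(B_-;u_0)\times\CC(D\times[0,1];u_0,u_1)\times\dots\times\CC(B_+;u_p),$$
where the functions indicate the germs on the disks. Up to canonical homotopy equivalence the factors do not depend on the $f_i$, and the face maps are given by gluing.

Let $\HH$ be the graded category whose objects are the functions $u$ and whose morphisms are the groups $H_*(\CC(D\times[0,1];u,u'))$. Its identities are the classes of invariant layers. Let $L_\pm(u)=H_*(\CC(B_\pm;u))$. Then $E^1_{p,*}$ is the $p$-th term of the bar construction of $(L_-,\HH,L_+)$, tensored with the span of the chains $f_0<\dots<f_p$.

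This last factor does not change the homology of any simplicial vector space. It suffices to check this for the chains of a standard simplex $\Delta^n$. There one obtains the chains of the set of pairs $(i,f)$, ordered by $i\le i'$ and $f<f'$, which is directed and hence acyclic. Therefore
$$E^2=\Tor^{\HH}(L_-,L_+).$$

\emph{Discarding the overtwisted part.} Each disk $D_i$ gives a central idempotent $\eps_i$ of $\HH$, acting on the ball $D_i\times[0,1]$. On $L_\pm$, it acts as the idempotent $\eps$ of the ball adjacent to $D_i$. The group $E^2$ splits according to the eigenvalues of the $\eps_i$. Disks adjacent to a common ball must have equal eigenvalues, and $H$ is connected. So only two summands remain, and $(1+\eps)E^2$ is the one in which every $\eps_i$ is zero.

Apply Lemma \ref{lem:ball} to this summand. An object whose dividing set has a closed component becomes zero, and isotopic dividing sets become isomorphic. Gluing is multilinear over $A$. It takes tight generators to the tight generator if their union is tight. If their union $\xi$ is overtwisted it takes them to zero, because $(1+\eps)[\xi]=0$.

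Let $d$ be the number of disks and $d_\pm$ the number of balls in $B_\pm$. We have shown that the category is equivalent to $\TT\otimes A^{\otimes d}$, and that the modules are $N_\pm\otimes A^{\otimes d_\pm}$. The K\"unneth formula gives the claim with
$$W=\Tor^{A^{\otimes d}}\big(A^{\otimes d_-},A^{\otimes d_+}\big).$$
The statement about $W_{*,0}$ follows from $A_0=\F$.

\emph{Naturality.} Decreasing $\delta$ gives a semi-simplicial subspace, and an isomorphism on $E^2$. Given a move, choose $\delta$ so small that the added annuli have an invariant neighborhood of width $\delta$. Extend each $f$ over them as a locally constant function, and each $u$ by their fixed dividing function. This defines a map of semi-simplicial spaces. On every ball it is $R$-linear and is given by gluing a fixed contact structure, so it induces the stated map. The action of $\eps$ is obtained in the same way, from an invariant collar with an overtwisted ball inserted away from $D$.
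\end{proof}

\subsection{Proof of Theorem \ref{thm:states}(b)}
Mark $\partial D$ at the points of $\Gamma_H$. Then $B_+$ is a piece from $\emptyset$ to $D$, and $B_-$ is a piece from $D$ to $\emptyset$. For a state $\Gamma$, let $X_\Gamma\in\MM(D)$ be the cap obtained by sliding each end $k+\frac12$ to $k+1$.

Reversing the orientation of all the pieces reverses the shift in (Z2). We orient them so that the shift takes $k+1$ back to $k$, and we compute $\SFH(H)$ with this orientation. By (Z1), (Z2) and the values of $\SFH$ on balls,
\begin{equation}\label{eq:ranks}
H\Hom(X_\Gamma,X_{\Gamma'})\cong\TT(\Gamma,\Gamma'),\quad
H\big([B_-](X_\Gamma)\big)\cong N_-(\Gamma),\quad
H\Hom(X_\Gamma,[B_+])\cong N_+(\Gamma).
\end{equation}
These isomorphisms are unique, since each group is $\F$ or $0$.

\emph{Bypass morphisms.} On the disk with six points, let $X_0,X_1,X_2$ be the caps of a triple, with a bypass from each to the next. The groups $H\Hom(X_i,X_i)$ and $H\Hom(X_i,X_{i+1})$ are non-zero, so $H\Hom(X_i,X_{i-1})=0$ by (C5). The maps of the triangle (Z4) are not all zero. Hence the triangle must run $X_0\to X_1\to X_2\to X_0$.

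By (Z1), a bypass attached to any piece $Q$ from $\emptyset$ to $D$ therefore gives a morphism $b:[Q]\to[Q']$ whose cone is the third member $[Q'']$. Apply to this triangle any of the functors that occur in \eqref{eq:ranks}. We get the groups of three sutured unions of balls that differ by a bypass triple. By (C5), if the first two groups are non-zero then the third vanishes. So \emph{$b$ induces a non-zero map whenever its source and target are both non-zero.}

\emph{The isomorphisms \eqref{eq:ranks} respect composition.} By (C4), a generator of $\TT(\Gamma,\Gamma')$ is a union of bypass layers, through states $\Gamma=\Gamma_0,\dots,\Gamma_n=\Gamma'$. Every $\TT(\Gamma,\Gamma_i)$ is non-zero. So the product of the corresponding morphisms $b$ is non-zero, and is the generator of $H\Hom(X_\Gamma,X_{\Gamma'})$. It acts non-trivially on one of the modules in \eqref{eq:ranks} exactly when that module is non-zero at all the $\Gamma_i$. As observed after (C5), this is also the condition for the glued balls to be tight.

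\emph{The spectral sequence.} Let $\FF\subseteq\MM(D)$ be the full subcategory of objects equivalent to some $X_\Gamma$. For $Z\in\MM(D)$, evaluation gives a map from the two-sided bar complex,
$$\operatorname{Bar}\big([B_-],\FF,\Hom(-,Z)\big)\longrightarrow[B_-](Z).$$
It is a quasi-isomorphism when $Z\in\FF$, and hence for all $Z$ by (Z3). For $Z=[B_+]$ the target computes $\SFH(H)$. Filter the source by bar length. By the previous step, the resulting spectral sequence has $E^2=T_*(H,D)$, compatibly with Euler vectors.

\emph{Naturality.} For a bypass move we use the morphism $b:[B_+]\to[B_+']$. It gives a filtered map and the required exact triangle. On $N_+$ it is non-zero whenever both sides are, so it induces on $T_*$ the map defined by the move.

For a finger move, let $U$ be the piece from $D$ to $D'$ that has vertical sutures and one more arc joining $p$ to $q$. By (Z1),
$$[B_+']\simeq[U]([B_+]),\qquad[B_-']\circ[U]\simeq[B_-],\qquad[U](X_\Gamma)\simeq X_{\Gamma'},$$
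where $\Gamma'$ is $\Gamma$ with the chord around $p$ added. So $[U]$ induces a filtered map of bar complexes, up to quasi-isomorphisms of the modules, and this map is an isomorphism on $\SFH$. Gluing to $U$ the piece with an arc joining $p-1$ to $p$ gives a product. Hence $[U]$ is injective on the homology of morphism complexes. It therefore sends generators to generators, and again induces on $T_*$ the map defined by the move.

The filtrations are exhaustive and bounded below. So if the colimit of the $E^2$ pages vanishes, then so does the colimit of the abutments. \qed

\section{Closed manifolds}\label{sec:closed}

The idea is the following. A contact structure on $Y$ restricts to a handlebody once we have chosen a Legendrian spine for the complementary handlebody. After infinitely many stabilizations this choice is a formal one, so the $h$-principle for $Y$ passes to the limit of the handlebodies. On the Floer side, a stabilization changes only the extreme $\Spinc$ summands, and the ones in the middle survive forever.

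\subsection{Stabilizing a spine}\label{subsec:spine}
Choose a Heegaard splitting $Y=H\cup V$ of genus $g\ge1$. Give $V$ a contact structure $\zeta$ that makes it a standard neighborhood of a Darboux ball $B$ together with $g$ Legendrian arcs. Let $\beta_1,\dots,\beta_g\subseteq\partial H$ be the meridians of the arcs. Each of the two regions into which $\Gamma_H$ divides $\partial H$ retracts onto a wedge of $g$ loops. The $j$-th loop crosses $\beta_j$ once and misses the other meridians.

Stabilize the arcs one at a time, using each sign infinitely often on each arc. We get standard neighborhoods $V=V_0\supseteq V_1\supseteq\cdots\supseteq B$, with complements $H_0\subseteq H_1\subseteq\cdots$. Extension by $\zeta$ makes $\CC(H_r)$ a subspace of $\CC(Y)$, and we write $\CC(H_r,\s)$ for its part in the class $\s$. We use the same notation for plane fields.

Cut $H_0$ into two balls by $g+1$ disks. By \ref{subsec:FT} and Lemma \ref{lem:moves}, the sequence $(H_r)$ refines to a sequence of moves. The Euler vectors of the plane fields on $H_r$ form a free orbit of $H_1(H)\cong\Z^g$, where $h$ acts by $\pm2(h\cdot D_i)_i$. Each of them determines a $\Spinc$ structure on $Y$, equivariantly with respect to $H_1(H)\to H_1(Y)$.

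\begin{lemma}\label{lem:limit}
If $\CC(Y,\s)\hookrightarrow\PP(Y,\s)$ is a weak homotopy equivalence, then $\eps$ is the identity on $\colim_rH_*(\CC(H_r,\s))$.
\end{lemma}
\begin{proof}
Both $\CC(Y)$ and $\PP(Y)$ fiber over $\NS^2$ by evaluation at the center of $B$. By Darboux's theorem with parameters, the fibers are equivalent to the spaces $\CC_B$ and $\PP_B$ of structures equal to $\zeta$ on $B$. So $\CC_B\to\PP_B$ is a weak equivalence in the class $\s$.

Since $\eps$ is the identity on the homology of plane fields, it suffices to show that
$$\colim_r\CC(H_r,\s)\rightarrow\colim_r\PP(H_r,\s)$$
is a weak equivalence. By Theorem \ref{thm:OT}, only injectivity on the $\pi_k$, $k\ge0$, needs proof.

Let $\xi_z\in\CC(H_r,\s)$, $z\in\partial\D^{k+1}$, extend to a family of plane fields $\eta_z\in\PP(H_r,\s)$ over $\D^{k+1}$. This extension is homotopic in $\PP_B$, relative to the boundary, to a family of contact structures $\xi_z$. The arcs of $V_r$ are tangent to $\eta_z$. So the homotopy makes them formal Legendrian arcs for $\xi_z$, which are Legendrian for $z\in\partial\D^{k+1}$ and near $B$.

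By Gray's theorem the family $\xi_z$ is trivial over the disk, so Theorem \ref{thm:FT} applies. For some $r'\geq r$, we get a family of $\xi_z$-Legendrian arcs which are the arcs of $V_{r'}$ for $z\in\partial\D^{k+1}$. Standard neighborhoods are unique up to a contractible choice. Hence there are contact embeddings
$$j_z:(V_{r'},\zeta)\rightarrow(Y,\xi_z),\qquad z\in\D^{k+1},$$
equal to the inclusion for $z\in\partial\D^{k+1}$.

Extend them to a family of diffeomorphisms $\varphi_z$ of $Y$. Then $\varphi_z^*\xi_z$ is a disk in $\CC(H_{r'})$. For $z\in\partial\D^{k+1}$, the map $\varphi_z$ is a diffeomorphism of the handlebody $H_{r'}$ relative to its boundary. These form a contractible group \cite{HatcherHaken,HatcherSmale}. So the boundary of the disk is homotopic to the original sphere, which is therefore null-homotopic in $\CC(H_{r'})$.
\end{proof}

\subsection{Floer classes that survive}

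\begin{lemma}\label{lem:survive}
Let $Y$ be a rational homology sphere and $\s\in\Spinc(Y)$. There are corresponding Euler vectors $e_r$, defined for large $r$ and inducing $\s$, such that $\colim_r\SFH(H_r;e_r)\neq0$.
\end{lemma}
\begin{proof}
Identify each $H_r$ with $H$. Its sutures are $\tau_1^{n_1}\cdots\tau_g^{n_g}\Gamma_H$, where $\tau_j$ is a Dehn twist along $\beta_j$ and $n_j$ is the number of stabilizations of the $j$-th arc. Write $H_1(H)$ multiplicatively. The classes $\mu_j=[\beta_j]$ generate the kernel of $H_1(H)\to H_1(Y)$. As $H_1(Y)$ is finite, they form a rational basis. Let $\ell_j:H_1(H)\to\Q$ be the dual basis. Below, $C\geq1$ is a sufficiently large constant that does not depend on $n=(n_1,\dots,n_g)$.

\emph{Step 1: the dimensions modulo two.} By \cite[Theorem 1.1 and Section 5]{FJR}, the Euler characteristics of the $\Spinc$ summands of a sutured handlebody are given by a Fox determinant. They are the coefficients of the determinant of the Fox derivatives of free generators of $\pi_1(R_-)$ with respect to free generators $x_i$ of $\pi_1(H)$.

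In our case the generators are $\hat\beta_j^{\,n_j}\lambda_j$. Here $\lambda_j$ is the $j$-th loop of the wedge, and $\hat\beta_j$ is $\beta_j$, suitably oriented and joined to the base point along $\lambda_j$. Let $b_j$ and $l_j$ be the rows of Fox derivatives of $\hat\beta_j$ and $\lambda_j$. We may then index the summands by $h\in H_1(H)$ so that their dimensions modulo two are the coefficients of
$$P_n=\det\Big((1+\mu_j+\dots+\mu_j^{n_j-1})\,b_j+\mu_j^{n_j}\,l_j\Big)_{j=1,\dots,g}\ \in\ \F[H_1(H)].$$

We claim that the coefficient of $h$ is $1$ whenever $C<\ell_j(h)<n_j-C$ for all $j$. Expand the determinant by rows. A term that involves $l_j$ is supported in $|\ell_j-n_j|\le C$. The remaining term is
$$\det(b_j)\prod_j(1+\mu_j+\dots+\mu_j^{n_j-1}).$$
Its coefficient at such an $h$ is the coefficient of the image of $h$ in the image $\Delta\in\Z[H_1(Y)]$ of $\det(b_j)$. The identities $\sum_i(b_j)_i(x_i-1)=\mu_j-1$ show that $\Delta(x_i-1)=0$ for all $i$. So all the coefficients of $\Delta$ are equal. They add up to $\pm|H_1(Y)|$, and hence they are $\pm1$. This proves the claim.

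Let $n'$ be obtained from $n$ by increasing $n_j$ by one, and assume that all the $n_k$ exceed $10C$. Subtracting rows gives
\begin{equation}\label{eq:difference}
P_{n'}+P_n=\mu_j^{n_j}E,\qquad P_{n'}+\mu_jP_n=E',
\end{equation}
where $E$ and $E'$ do not depend on $n_j$ and are supported in $|\ell_j|\le C$. Neither is zero, because by the claim the support of $P_n$ becomes arbitrarily large as $n_j$ grows.

\emph{Step 2: the third term is narrow.} Consider the third member of the triple for a stabilization of the $j$-th arc. We show that $\ell_j$ varies by at most $C$ on the support of its Floer homology.

By \ref{subsec:FT}, its sutures are $\prod_{k\neq j}\tau_k^{n_k}\,\Gamma''$, for one of two fixed multicurves $\Gamma''$. Twisting the sutures along $\beta_k$ is the same as performing surgery on a copy $c_k$ of $\beta_k$ pushed into $H$. Choose a sutured Heegaard diagram for $(H,\Gamma'')$ whose surface contains the $c_k$, $k\ne j$, disjointly and with the framings given by $\partial H$. Twisting one family of attaching curves along the $c_k$ gives diagrams for all $n$. They are admissible because $H_2(H)=0$.

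In these diagrams, the difference class of two generators is represented by a bounded number of arcs from a fixed finite list, together with multiples of the $c_k$. Since $\ell_j(c_k)=0$ for $k\neq j$, the value of $\ell_j$ on this class is bounded.

\emph{Step 3: the middle survives.} Finger moves induce isomorphisms. So do trivial bypasses, because the third member of their triple has a contractible component. It remains to consider the bypass move that stabilizes the $j$-th arc. By (Z3), its map takes the summand $h$ to the summand $vh$ for a fixed $v\in H_1(H)$. By exactness, the dimensions modulo two of the third term are the coefficients of
$$Z=P_{n'}+vP_n .$$
By Step 2, $\ell_j$ varies by at most $C$ on the support of $Z$.

For $P\ne0$, let $P^{\min}$ and $P^{\max}$ be the parts of $P$ on which $\ell_j$ is minimal and maximal. If $P_{n'}^{\min}\neq vP_n^{\min}$, then $Z$ has a term with $\ell_j\le2C$. If $P_{n'}^{\max}\neq vP_n^{\max}$, then $Z$ has a term with $\ell_j\geq n_j-2C$. These cannot both happen. On the other hand, \eqref{eq:difference} gives $P_{n'}^{\min}=P_n^{\min}$ and $P_{n'}^{\max}=\mu_jP_n^{\max}$. As $H_1(H)$ is torsion free, we conclude that $v=1$ or $v=\mu_j$.

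If $v=1$, then $Z=\mu_j^{n_j}E\neq0$. By Step 2 the whole third term is then supported in $\ell_j\ge n_j-2C$. If $v=\mu_j$, then $Z=E'\neq0$, and the third term is supported in $\ell_j\le2C$. In either case, a summand $h$ in the box
$$2C<\ell_k(h)<n_k-2C,\qquad k=1,\dots,g,$$
is mapped isomorphically onto a summand in the corresponding box for $n'$. These summands are non-zero by Step 1, so they are non-zero in the colimit.

Their Euler vectors are those of contact structures on $H_r$, because the corresponding groups $T_*$ are non-zero. For large $n$ the box meets every coset of $\langle\mu_1,\dots,\mu_g\rangle$. Hence one of these Euler vectors induces $\s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $Y$ be a rational homology sphere, let $\s\in\Spinc(Y)$, and take the Euler vectors of Lemma \ref{lem:survive}. By Theorem \ref{thm:states}(b), the limit group $T_*$ is non-zero. By Theorem \ref{thm:states}(a), $\eps$ is not the identity on $\colim_rH_*(\CC(H_r;e_r))$. This is a direct summand of $\colim_rH_*(\CC(H_r,\s))$, so (ii) follows from Lemma \ref{lem:limit}.

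For (i), write $Y=Y^1\#Y^2$. Here $Y^1$ is a rational homology sphere and $Y^2$ is a sum of prime manifolds with positive first Betti number; either may be $\NS^3$. Each prime summand of $Y^2$ has a positive tight contact structure. This is clear for $\NS^1\times\NS^2$, and follows from \cite{Gabai,ET} for irreducible summands. So $Y^2$ has a tight contact structure $\xi$ by \cite{Colin}.

Carry out the construction of \ref{subsec:spine} for both manifolds. For $Y^1$ we have just found Euler vectors with non-zero limit group $T_*^1$. For $Y^2$, choose the spine Legendrian for $\xi$ and let $\zeta$ be the restriction of $\xi$. The class of $\xi$ in $H_0(\CC(H_r))$ is never fixed by $\eps$, since $\xi$ is tight. By Theorem \ref{thm:states}(a), the corresponding limit group $T_*^2$ is non-zero too.

Now form boundary connected sums at points of the dividing sets. Choose these points in the upper balls, next to the Darboux balls and away from all the moves. We obtain the construction of \ref{subsec:spine} for $Y$, except that there are two lower balls and one upper ball. The dividing set of the upper ball is connected exactly when those of its two summands are. Hence the category and both modules are tensor products, compatibly with the moves, and the limit group for $Y$ is
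$$T_*^1\otimes T_*^2\neq0 .$$
Theorem \ref{thm:states}(a) and Lemma \ref{lem:limit} show that $\CC(Y)\hookrightarrow\PP(Y)$ is not a weak homotopy equivalence. \qed

\section{Applications to overtwisted contact $3$-manifolds}\label{sec:applications}

In this section we deduce the two corollaries from Theorem \ref{thm:main}.

\subsection{Proof of Corollary \ref{cor:spheres}}
All the contact structures under consideration are overtwisted. By Theorem \ref{thm:OT}, their inclusion into plane fields is bijective on $\pi_0$ and surjective on every homotopy group. By Theorem \ref{thm:main} it is not a weak homotopy equivalence. So it fails to be injective on some $\pi_k$ with $k\ge1$. \qed

\subsection{Proof of Corollary \ref{cor:bypasses}}
Let $\CC_B$ and $\PP_B$ be the spaces of contact structures and plane fields that agree with $\xi$ near $B$. As in the proof of Lemma \ref{lem:limit}, the map $\CC_B\to\PP_B$ has the same homotopy fibers as $\CC(Y)\to\PP(Y)$. So it is not a weak equivalence from the component of $\xi$ to the corresponding component of $\PP_B$.

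Let $\mathcal E$ be the space of pairs $(\xi',b)$, where $\xi'\in\CC_B$ and $b$ is an exterior bypass embedding for $\xi'$ with the fixed germ along $\gamma$. Forgetting $\xi'$ gives a fibration over the space of smooth half-disks with that germ, which is contractible. Its fiber over a half-disk $b_0$ is equivalent to the space of contact structures with a fixed germ along $B\cup b_0$. By (C1) this germ is overtwisted. By Theorem \ref{thm:OT}, the fiber is thus equivalent to the space of plane fields fixed near $B\cup b_0$, and hence to $\PP_B$. We conclude that the composition
$$\mathcal E\rightarrow\CC_B\rightarrow\PP_B$$
is a weak homotopy equivalence.

By Gray's theorem the first map is a fibration, with fiber $\mathcal B_\gamma(\partial B,(Y,\xi))$ over $\xi$. Some structure in the image of $\mathcal E$ is homotopic to $\xi$ as a plane field. Both are overtwisted, so they lie in the same component of $\CC_B$, and the fiber is non-empty. If it were weakly contractible, the second map would be a weak equivalence on the component of $\xi$. Hence it contains an essential sphere, possibly of dimension zero. By \cite[Theorem 1.1]{FF}, that sphere has no bypass in the middle. This proves (i).

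For (ii), repeat the argument with the structures that agree with $\xi$ at one point, and with overtwisted disk embeddings that have a fixed $1$-jet at that point. The smooth disks with a fixed $1$-jet form a contractible space, so Theorem \ref{thm:OT} applies as before. It follows that the fiber of $\ev_0$ is not weakly contractible. \qed

\end{document}
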